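\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\RR{\mathbb R}\def\TT{\mathbb T}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}
\def\e{\varepsilon}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cP{\mathcal P}
\def\cN{\mathcal N}\def\cU{\mathcal U}\def\cW{\mathcal W}

\begin{document}
\title{Topological rigidity of non-invertible Anosov maps\\ on tori of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify up to topological conjugacy the smooth maps that are $C^1$-close to a non-invertible, non-expanding, irreducible hyperbolic endomorphism $A$ of $\TT^d$. Apart from the class of $A$, every topological conjugacy class is a single $C^\infty$ conjugacy class. There is no restriction on the dimension, on the spectrum of $A$, or on the regularity of the unstable holonomy. The main step is that conjugacies between perturbations of a hyperbolic endomorphism are smooth along stable leaves, provided that it has no invertible factor. Away from linear maps, we determine the accessibility classes of every toral Anosov map, and show that topological conjugacy implies smooth conjugacy on an open and dense set.
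\end{abstract}

\section{Introduction}

Two self-maps $f,g$ of a closed manifold are \emph{topologically conjugate} if $h\circ f=g\circ h$ for some homeomorphism $h$ homotopic to the identity. They are \emph{smoothly conjugate} if $h$ can be chosen to be a $C^\infty$ diffeomorphism. For the classical hyperbolic systems these relations are very different. Expanding maps \cite{Sh,Gr} and Anosov diffeomorphisms of tori \cite{Fr,Ma} are topologically conjugate to affine models, so an open set of maps lies in one topological class. The eigenvalues at periodic points divide this class into an infinite-dimensional family of smooth classes.

Both families are contained in the following one.

\begin{definition}[\cite{MP}]
A local diffeomorphism $f$ of a closed manifold $M$ is an \emph{Anosov map} if $Df$ uniformly contracts a continuous invariant subbundle $E^s$ and uniformly expands $TM/E^s$.
\end{definition}

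Each backward orbit of a point determines an unstable subspace and an unstable manifold at that point. The map is \emph{special} if the subspace never depends on the backward orbit. Non-invertible Anosov maps with $E^s\ne0$ are not structurally stable \cite{MP,Pr}, and Gu and Shi \cite{GS} found the moduli on $\TT^2$. There the stable exponents of periodic points form a complete topological invariant, every topological conjugacy is smooth along stable leaves, and the periodic Jacobians then determine the smooth class.

Their topological results extend to irreducible maps of $\TT^d$ with $\dim E^s=1$. The proof that conjugacies are smooth along stable leaves uses this hypothesis twice: the unstable holonomy is $C^1$, and a map is either special or accessible by unstable manifolds. Neither statement survives when $\dim E^s\ge2$. The closest earlier result in that case is due to An, Gan, Gu and Shi \cite{AGGS}. They treat a perturbation of an irreducible $A$ with real simple stable spectrum, and show that a conjugacy \emph{to $A$ itself} is $C^{1+\beta}$ along stable leaves. See \cite{GL} for nilmanifolds.

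We write $\cN(\TT^d)$ for the set of $C^\infty$ non-invertible Anosov maps of $\TT^d$ with $E^s\neq0$. Such a map is homotopic to a hyperbolic integer matrix $A$, its \emph{linearization}, with splitting $\RR^d=L^s\oplus L^u$. We call $A$ \emph{irreducible} if its characteristic polynomial is irreducible over $\QQ$. As in \cite{GL}, we call it \emph{totally non-invertible} if this polynomial has no nonconstant monic factor in $\ZZ[t]$ with constant term $\pm1$. A non-invertible irreducible matrix is totally non-invertible.

\subsection{Topological classification near linear maps}

Our main result is the following classification.

\begin{theorem}\label{thm:main}
Let $A\in\cN(\TT^d)$ be linear and irreducible. There is a $C^1$-neighborhood $\cU$ of $A$ such that two $C^\infty$ maps $f,g\in\cU$ are topologically conjugate if and only if they are both special or they are smoothly conjugate. If $f$ is not special, every topological conjugacy between $f$ and $g$ is a $C^\infty$ diffeomorphism.
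\end{theorem}

The special maps form the topological class of $A$. This class is a true exception, since it contains $A+\phi$ for every $C^1$-small smooth $\phi:\TT^d\to L^u$. Along stable leaves there is no exception, and irreducibility is not needed.

\begin{theorem}\label{thm:stable}
Let $A\in\cN(\TT^d)$ be linear and totally non-invertible. There is a $C^1$-neighborhood $\cU$ of $A$ such that every topological conjugacy $h$ between two $C^\infty$ maps $f,g\in\cU$, and its inverse, are uniformly $C^\infty$ along stable leaves.
\end{theorem}

\begin{corollary}
In Theorem \ref{thm:stable}, the linear maps $Df^n|E^s_f(p)$ and $Dg^n|E^s_g(h(p))$ are conjugate whenever $f^n(p)=p$.
\end{corollary}

\begin{remark}
The eigenvalues of $A$ may be complex, resonant or repeated, and no bunching is assumed. The algebraic hypothesis is sharp. If it fails, write $A=A_1\times A_2$ over $\QQ$, where $A_1$ collects the factors with constant term $\pm1$. Then $A_1$ is an Anosov automorphism of a quotient torus. Let $F_1$ lift a perturbation of $A_1$ that changes the stable Jacobian at the fixed point $0$. The map $F_1\times A_2$ descends to $\TT^d$ and is conjugate to $A$, but it violates the corollary.
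\end{remark}

The \emph{$u$-accessibility class} of a point consists of the points joined to it by a finite chain of unstable manifolds, with arbitrary backward orbits \cite{GS}. The next theorem replaces the dichotomy of Gu and Shi. It is global. Here $\Phi$ is the conjugacy from a lift of $f$ to $A$ on $\RR^d$.

\begin{theorem}\label{thm:acc}
For every $f\in\cN(\TT^d)$ there is an $A$-invariant subspace $L\supset L^u$ such that the $u$-accessibility classes of $f$ are the projections of the sets $\Phi^{-1}(z+L)$, $z\in\RR^d$. The map $f$ is special if and only if $L=L^u$.
\end{theorem}

\begin{remark}
Intermediate subspaces occur even for irreducible $A$. If $v$ is a stable eigenvector, then $\Phi-\mathrm{Id}$ takes values in $\RR v$ for $f=A+\phi v$. When $f$ is not special, Theorem \ref{thm:acc2} below gives $L=L^u\oplus\RR v$.
\end{remark}

\subsection{Smooth classification of general Anosov maps}

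The passage from stable leaves to the whole torus does not require closeness to a linear map.

\begin{theorem}\label{thm:upgrade}
Let $f,g\in\cN(\TT^d)$ be conjugate by $h$. Assume that $f$ is not special and has irreducible linearization. If $h$ is uniformly $C^\infty$ along stable leaves, then it is a $C^\infty$ diffeomorphism.
\end{theorem}

For typical maps no assumption on $h$ or on the linearization is needed.

\begin{theorem}\label{thm:generic}
Let $f\in\cN(\TT^d)$. Suppose that at some point the unstable subspaces of all backward orbits span the tangent space and have zero intersection. Then every topological conjugacy from $f$ to a $C^\infty$ Anosov map is a $C^\infty$ diffeomorphism. The hypothesis holds on a $C^1$-open and $C^\infty$-dense subset of $\cN(\TT^d)$.
\end{theorem}

\begin{remark}
On $\TT^2$ the hypothesis says that $f$ is not special. Thus, for such smooth maps, the Jacobian condition in \cite{GS} holds automatically. For other situations in which a continuous conjugacy is forced to be smooth, see \cite{GLR} and the references there.
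\end{remark}

\begin{remark}
We do not prove Theorem \ref{thm:stable} for all maps homotopic to $A$. The case left open consists of maps far from $A$ that fail the hypothesis of Theorem \ref{thm:generic}. Nor do we prove that stable periodic data suffice for conjugacy when $\dim E^s\ge2$.
\end{remark}

To prove Theorem \ref{thm:stable}, we look at a possible singularity of $h$ along stable leaves at a very small scale. Backward iteration shows that it hardly changes along any unstable manifold. Accessibility and density of the preimages of $A$ then show that it looks the same at all points, up to a linear distortion. A pigeonhole argument removes the distortion and proves that there is no singularity.

Several ideas have earlier sources. Transport along accessible paths goes back to Brin \cite{Bri}, and smoothness from homogeneity to \cite{RSS,Wi}. Density of preimages was used in \cite{AGGS}, and translation invariance was used to straighten foliations in \cite{GoS}. Accessibility classes with two-dimensional center were described in \cite{RH,RHV}. In place of their planar topology we use a homological argument in the spirit of \cite{BB}. Lemma \ref{lem:web} is related to the rigidity of smooth webs \cite{DJ} and to Journ\'e's theorem \cite{Jo}.

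\medskip
\noindent{\bf Organization of this paper:} Section \ref{sec:prelim} sets up the linear coordinates and the normal forms. Section \ref{sec:acc} proves Theorem \ref{thm:acc}, using a proposition on groups of homeomorphisms whose proof is in the Appendix. Section \ref{sec:stable} proves Theorem \ref{thm:stable}. Section \ref{sec:web} proves Theorems \ref{thm:upgrade}, \ref{thm:main} and \ref{thm:generic}.

\section{Linear coordinates and normal forms}\label{sec:prelim}

\subsection{Anosov maps on the universal cover}

Let $f\in\cN(\TT^d)$, let $F:\RR^d\to\RR^d$ be a lift, and put $T_n(x)=x+n$ for $n\in\ZZ^d$. The following facts are standard; see \cite{AH,Pr} and \cite[Section 2.1]{GS}.

\begin{proposition}\label{prop:basic}
\begin{enumerate}
\item The map $f$ is transitive, and its local unstable manifolds depend continuously on the backward orbit.
\item The lift $F$ is an Anosov diffeomorphism. Its foliations $\cF^s,\cF^u$ have uniformly $C^\infty$ leaves and uniformly H\"older tangent bundles $E^s,E^u$. The foliation $\cF^s$ is invariant under every $T_n$.
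\item There is a unique homeomorphism $\Phi$ at bounded distance from the identity with $\Phi F=A\Phi$. Both $\Phi^{\pm1}$ are uniformly continuous, and $\Phi$ sends the leaves of $\cF^{s/u}$ to the translates of $L^{s/u}$.
\item The map $f$ is special if and only if $\Phi$ commutes with every $T_n$, and if and only if $f$ is topologically conjugate to $A$.
\end{enumerate}
\end{proposition}

If $h$ conjugates $f$ to $g$, we take a lift $H$ of $h$ and put $G=HFH^{-1}$. The map $H$ commutes with every $T_n$. The maps $H^{\pm1}$ and $\Phi^{\pm1}$ are H\"older, with exponents that depend only on Lipschitz constants and rates of hyperbolicity. Indeed, two points at distance $\rho$ have close orbits for a time comparable to $\log(1/\rho)$ in both directions. So do their images, which are therefore at a distance bounded by a power of $\rho$.

Put $\cF^u_n=T_n^{-1}\cF^u$ and $E^u_n(x)=E^u(x+n)$. The orbits of the points $x+n$ project to a dense subset of the backward orbits of the projection of $x$. Hence every local unstable manifold of $f$ lifts to a $C^1$-limit of discs in the leaves $\cF^u_n(x)$.

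In linear coordinates the deck transformations become
\[
\tilde T_n(z):=\Phi T_n\Phi^{-1}(z)=z+n+\sigma_n(z).
\]
The functions $\sigma_n$ are uniformly continuous and uniformly bounded, and $\sigma_{An}(Az)=A\sigma_n(z)$. Consequently, as in \cite{AGGS},
\begin{equation}\label{eq:sigma}
\sigma_n(z)\in L^s,\qquad \sup_{n\in A^j\ZZ^d}\|\sigma_n\|_{C^0}\to0\quad(j\to\infty).
\end{equation}

The subspace $L^u$ has dense image in $\TT^d$, because an integer covector that annihilates it tends to $0$ under the powers of $A^T$. If $A$ is irreducible, every nonzero invariant subspace has dense image, because its integer annihilator spans a proper invariant rational subspace.

\begin{lemma}\label{lem:trans}
Let $V$ be an $A$-invariant subspace with dense image in $\TT^d$.
\begin{enumerate}
\item Every translation of $\RR^d$ is a uniform limit of maps $z\mapsto\tilde T_n(z+v)$ with $v\in V$.
\item If every $\sigma_n$ is constant on $V$ modulo a subspace $L'$, then every $\sigma_n$ takes its values in $L'$.
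\end{enumerate}
\end{lemma}

\begin{proof}
The group $V+A^j\ZZ^d$ is dense for every $j$, so (1) follows from \eqref{eq:sigma}. For (2), use
\[
\sigma_n(\tilde T_mz)+\sigma_m(z)=\sigma_{n+m}(z)=\sigma_m(\tilde T_nz)+\sigma_n(z).
\]
Every point is a limit of points $\tilde T_m(v)$ with $v\in V$, $m\in A^j\ZZ^d$ and $j\to\infty$. By \eqref{eq:sigma}, $\sigma_n$ is therefore constant on $\RR^d$ modulo $L'$. These constants form a bounded homomorphism $\ZZ^d\to\RR^d/L'$, so they vanish.
\end{proof}

\begin{lemma}\label{lem:dense}
If $A$ is totally non-invertible, then $A^{-k}\ZZ^d$ is $C2^{-k/d}$-dense in $\RR^d$.
\end{lemma}

\begin{proof}
Let $m=(A^T)^km'$ with $0\ne m'\in\ZZ^d$, and let $q$ be the dimension of the cyclic subspace of $m'$. The determinant of $A^T$ on this subspace has modulus at least $2$. Hence
\[
C|m|^q\ge|m\wedge A^Tm\wedge\dots\wedge(A^T)^{q-1}m|\ge2^k .
\]
So nonzero vectors of the lattice dual to $A^{-k}\ZZ^d$ have length at least $C^{-1}2^{k/d}$. The covering radius of a lattice times the minimal length in its dual is bounded in terms of $d$ \cite[Chapter XI]{Ca}.
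\end{proof}

\subsection{Polynomials on stable leaves}\label{sub:nf}

In this subsection and in Section \ref{sec:stable}, the matrix $A$ is fixed, $\e>0$ is small, and $f,g$ lie in a $C^1$-neighborhood $\cU$ of $A$ chosen after $\e$. The letters $K$ (large) and $c,\theta$ (small) denote positive constants that \emph{depend only on $A$}. They may change from line to line, and ``H\"older'' means with such an exponent $\theta$. The constants $C$ may also depend on $\e,f,g,h$. We choose $\e$ last, so that $K\e$ is smaller than each of the finitely many positive constants with which it is compared.

Let $e^{-\chi_1}<\dots<e^{-\chi_m}<1$ be the moduli of the stable eigenvalues of $A$. Over the inverse limit of $f$ there is a continuous invariant splitting $E^s=E_1\oplus\dots\oplus E_m$. In a suitable metric, $Df$ multiplies lengths in $E_i$ by factors between $e^{-\chi_i-\e}$ and $e^{-\chi_i+\e}$. Give the linear coordinates on $E_i$ the \emph{weight} $\chi_i$, and give a monomial the sum of the weights of its factors. The set of weights is discrete, and $w^+$ denotes the successor of $w$.

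The normal form theorem, applied over the inverse limit, gives the following.

\begin{proposition}[{\cite{GK}, \cite[Theorem 4.3(1$'$), Corollary 4.4, Remark 4.5]{Ka}}]
There are diffeomorphisms $t^x=(t_1,\dots,t_m):\cF^s(x)\to\bigoplus_iE_i(x)$, $x\in\RR^d$, with $t^x(x)=0$ and identity derivative at $x$. They and their inverses are uniformly $C^\infty$ on balls of any fixed radius. The $i$-th component of $t^{Fx}\circ F\circ(t^x)^{-1}$ is a polynomial all of whose monomials have weight $\chi_i$.
\end{proposition}

For a weight $w\le\chi_1$, let $\cP_w(x)$ be the space of functions on $\cF^s(x)$ that are polynomials of weight at most $w$ in $t^x$. We norm it by the supremum on the unit disc around $x$. Composition with $F$ preserves the homogeneous polynomials of weight $w$. It acts on them by bounded block triangular matrices, whose diagonal blocks come from $DF$. Thus such a polynomial $p$ at $F^kx$ satisfies
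\begin{equation}\label{eq:rate}
C^{-1}e^{-(w+K\e)k}\|p\|\le\|p\circ F^k\|\le Ce^{-(w-K\e)k}\|p\|.
\end{equation}

Fix an integer $r>1+\chi_1/\chi_m$. By \eqref{eq:rate}, $|t_i\circ F^k|\le C_Re^{-(\chi_i-K\e)k}$ on the stable disc $D_R(x)$ of radius $R$. Taylor's formula then gives, for $u$ smooth on $D_1(F^kx)$ and $k$ large in terms of $R$,
\begin{equation}\label{eq:taylor}
\operatorname{dist}_{C^0(D_R(x))}\big(u\circ F^k,\cP_w(x)\big)\le C_R\,e^{-(w^+-K\e)k}\|u\|_{C^r}.
\end{equation}

Stable leaves are graphs over $L^s$, and we use this to compare functions on different leaves. On bounded sets the graphs depend on $x$ in a H\"older way, since $\Phi^{\pm1}$ are H\"older.

\begin{lemma}\label{lem:poly}
The space $\cP_w(x)$ depends only on the leaf $\cF^s(x)$, and $\cP_w(x+n)\circ T_n=\cP_w(x)$. These spaces form a H\"older vector bundle over $\TT^d$.
\end{lemma}

\begin{proof}
Take $p\in\cP_w(x')$ of norm one and write $p=p_k\circ F^k$. By \eqref{eq:rate}, $p_k$ has $C^r$ norm at most $Ce^{(w+K\e)k}$ on discs of fixed size around $F^kx'$.

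Suppose that $x'\in\cF^s(x)$ or $x'\in x+\ZZ^d$. Apply \eqref{eq:taylor} to $p_k$, translated if necessary. On each disc, $p$ is within $C_Re^{-(w^+-w-K\e)k}$ of $\cP_w(x)$. Letting $k\to\infty$ proves the first assertion.

Now let $|x-x'|=\rho$ be small, and take $k\approx c\log(1/\rho)$ so that $|F^kx-F^kx'|\le1$. Extend $p_k$ to be constant along $L^u$. The restrictions of $p_k\circ F^k$ to $D_R(x)$ and $D_R(x')$ differ by at most $C_Re^{Kk}\rho^\theta$. By \eqref{eq:taylor}, the first restriction is within $C_Re^{-(w^+-w-K\e)k}$ of $\cP_w(x)$. For small $c$, both errors are bounded by a fixed power of $\rho$. So the spaces are H\"older in the $C^0$ norm on each disc, and Lagrange interpolation gives local H\"older bases. As all derivatives are bounded, these bases are also H\"older in $C^r$.
\end{proof}

A chart $(t_1,\dots,t_m)$ on $\cF^s(x)$ is \emph{adapted at $x$} if it vanishes at $x$ and the $\dim E_i$ components of $t_i$ belong to $\cP_{\chi_i}(x)$. Two adapted charts are related by a triangular map
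\begin{equation}\label{eq:tri}
t_i'=a_it_i+(\text{a polynomial of weight}\le\chi_i\text{ in }t_{i+1},\dots,t_m),\qquad a_i\text{ invertible}.
\end{equation}
The map $F$ has the same form in adapted charts. So does the transition between charts adapted at two points of one leaf, with constant terms allowed. By Lemma \ref{lem:poly}, adapted charts can be chosen locally to be H\"older in $x$.

The sets $W^i(x)=\{t_{i+1}=\dots=t_m=0\}$ therefore form foliations invariant under $F$ and every $T_n$. Here $W^0(x)=\{x\}$ and $W^m(x)=\cF^s(x)$.

\section{Accessibility classes of toral Anosov maps}\label{sec:acc}

Let $\phi^1,\phi^2,\dots$ be continuous flows on $\RR^d$, and let $\cG$ be the group they generate. Let $\cG_N$ be the set of compositions of $N$ maps $\phi^j_t$ with $j\le N$ and $|t|\le N$. A homeomorphism $T$ is \emph{normalizing} if for every $N$ there is $N'$ with $T^{\pm1}\cG_NT^{\mp1}\subset\cG_{N'}$. Elements of $\cG$ are normalizing. So are homeomorphisms that permute the flows by conjugation, and compositions of these two kinds of maps.

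\begin{proposition}\label{prop:orbit}
Assume that every translation of $\RR^d$ is a uniform limit of normalizing homeomorphisms. Then the orbits of $\cG$ are the translates of a linear subspace $L_\cG$. Moreover, for every $R$ there is $N$ such that $z+v\in\cG_Nz$ whenever $v\in L_\cG$ and $|z|,|v|\le R$.
\end{proposition}

The proof is in the Appendix. Now let $f\in\cN(\TT^d)$ be arbitrary. Call $(x,x')$ a \emph{leg of size at most $N$} if, for some $n$, the vector $\Phi(x'+n)-\Phi(x+n)$ lies in $L^u$ and has length at most $N$. Thus $x'\in\cF^u_n(x)$.

\begin{theorem}\label{thm:acc2}
Let $L$ be the span of $L^u$ and all values of the functions $\sigma_n$. Two points $x,y\in\RR^d$ are joined by a chain of legs if and only if $\Phi x-\Phi y\in L$. For every $R$ there is $N$ such that, if also $|x-y|\le R$, one can use $N$ legs of size at most $N$.
\end{theorem}

\begin{proof}
Take the flows $z\mapsto\tilde T_n^{-1}(\tilde T_nz+te)$, where $n\in\ZZ^d$ and $e$ runs through a basis of $L^u$. The orbits of $\cG$ are the images under $\Phi$ of the classes of points joined by legs. The maps $\tilde T_n$ permute these flows, and $\cG$ contains the translations by $L^u$. By Lemma \ref{lem:trans}(1), Proposition \ref{prop:orbit} applies.

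Each flow moves points by vectors of $L$, so $L^u\subset L_\cG\subset L$. For $v\in L^u$, the points $\tilde T_n(0)$ and $\tilde T_n(v)$ lie in one orbit. Hence $\sigma_n(v)-\sigma_n(0)\in L_\cG$, and Lemma \ref{lem:trans}(2) gives $L\subset L_\cG$.

Legs and their sizes are invariant under deck transformations. We may therefore take $x$ in a fixed fundamental domain, and the uniform statement follows from Proposition \ref{prop:orbit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:acc}]
The subspace $L$ is invariant since $\sigma_{An}\circ A=A\sigma_n$. It equals $L^u$ exactly when all $\sigma_n$ vanish. The sets $\Phi^{-1}(z+L)$ are closed and are permuted by the deck transformations. They are saturated by every $\cF^u_n$, hence by the lifts of all unstable manifolds. Theorem \ref{thm:acc2} finishes the proof.
\end{proof}

\section{Regularity of the conjugacy on stable leaves}\label{sec:stable}

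In this section $A$ is totally non-invertible, and the conventions of Subsection \ref{sub:nf} are in force.

\subsection{Invariant families of distributions}

A \emph{narrow bundle of rate $\beta$} is a H\"older vector bundle $B$ over $\TT^d$, together with a H\"older family of isomorphisms $f_*:B_x\to B_{f(x)}$, such that
\[
\|(e^{-\beta k}f_*^k)^{\pm1}\|\le Ce^{K\e k}\qquad(k\ge0).
\]
Fix isomorphisms $\iota_{xy}:B_x\to B_y$, uniformly bounded together with their inverses, that are within $Cd(x,y)^\theta$ of the identity in local H\"older trivializations. For an invertible affine map $\alpha(t)=v+at$, put $[\alpha]=\max\{2,|v|,\|a\|,\|a^{-1}\|\}$.

\begin{proposition}\label{prop:key}
Let $V$ and $B$ be narrow bundles of rates $-\chi\le-\chi_m$ and $\beta$, whose ranks and rates are bounded in terms of $A$. For $x\in\TT^d$, let $\vartheta_x$ be a $B_x$-valued distribution on $V_x$. Assume the following.
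\begin{enumerate}
\item[(a)] $\vartheta_{f(x)}(f_*s)=f_*\vartheta_x(s)$.
\item[(b)] In local H\"older trivializations, $\vartheta_x$ is bounded and H\"older in $x$ as a functional on the $C^r$ test functions supported in any fixed ball.
\item[(c)] For $v\in V_x$ with $|v|\le1$, there are $y\in\TT^d$ and isomorphisms $a:V_x\to V_y$, $b:B_x\to B_y$ such that $[a],[b]\le C$ and $\vartheta_y(as)=b\,\vartheta_x(v+s)$.
\end{enumerate}
Then every $\vartheta_x$ is a constant function.
\end{proposition}

\begin{proof}
Let $q$ be the rank of $V$. Fix a smooth function $\eta$ of integral one, supported in the unit ball of $\RR^q$. For an invertible affine map $\alpha:\RR^q\to V_x$, set
\[
\Psi(x,\alpha)=\int\vartheta_x(\alpha(t))\,\eta(t)\,dt\in B_x .
\]
By (a), $\Psi(f(x),f_*\alpha)=f_*\Psi(x,\alpha)$. We claim that, for $l\le2$,
\begin{equation}\label{eq:psi}
\|D^l_\alpha\Psi(x,\alpha)\|\le C[\alpha]^K,\qquad
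|\Psi(y,\iota_{xy}\alpha)-\iota_{xy}\Psi(x,\alpha)|\le C[\alpha]^Kd(x,y)^\theta .
\end{equation}
If $\alpha$ sends the unit ball into a ball of fixed size around $0$, this follows from (b). In general, first apply $f^j$ with $j\le K\log[\alpha]$ to reach that case. The norms of $f_*^{\pm j}$ are at most $Ce^{Kj}$, and by telescoping so are their H\"older constants. This proves \eqref{eq:psi}.

Pulling back along any backward orbit shows that the rescaled functions $\Psi_j(x,\alpha)=e^{-\beta j}\Psi(x,e^{-\chi j}\alpha)$ satisfy
\begin{equation}\label{eq:psij}
\|D^l_\alpha\Psi_j(x,\alpha)\|\le C[\alpha]^Ke^{K\e j}\qquad(j\ge0,\ l\le2).
\end{equation}
Let $k$ be a large integer. We write $X\lesssim Y$ for $X\le C[\alpha]^Ke^{K\e k}Y$.

\medskip\noindent\emph{Step 1. For all $x,y\in\TT^d$ there are isomorphisms $a:V_x\to V_y$ and $b:B_x\to B_y$ with $[a],[b]\le Ce^{K\e k}$ such that, for every $\alpha$,}
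\begin{equation}\label{eq:hom}
|\Psi(y,a\alpha)-b\,\Psi(x,\alpha)|\lesssim e^{-ck}.
\end{equation}

Lift $x,y$ to $\RR^d$; we use the same letters for points and their projections. By Lemma \ref{lem:dense} there is $n\in\ZZ^d$ such that $y'=\Phi^{-1}(\Phi x+A^{-k}n)$ satisfies $|y'-y|\le Ce^{-ck}$. Then
\[
\Phi(F^kx+n)-\Phi(F^ky')=\sigma_n(A^k\Phi x)
\]
is a bounded vector of $L$. By Theorem \ref{thm:acc2} there is a chain of legs
\[
F^kx+n=p_0,\ p_1,\ \dots,\ p_N=F^ky'
\]
whose number and sizes are bounded independently of $x,y,k$.

For the $l$-th leg there are backward $f$-orbits $(z_j)$ of $p_{l-1}$ and $(z'_j)$ of $p_l$ with $d(z_j,z'_j)\le Ce^{-cj}$. On $V$ and on $B$, consider
\[
f_*^j\circ\iota_{z_jz'_j}\circ f_*^{-j}.
\]
Consecutive terms of this sequence differ by at most $Ce^{K\e j-cj}$, and the same holds for their inverses. So the terms with $j=k$, which we call $a_l$ and $b_l$, satisfy $[a_l],[b_l]\le C$.

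Put $\alpha_l=a_l\cdots a_1f_*^k\alpha$, where $f_*^k$ is taken along the orbit of $x$. Pulling $\alpha_{l-1}$ back to $z_k$ gives an affine map with $[f_*^{-k}\alpha_{l-1}]\le Ce^{K\e k}[\alpha]$. Apply \eqref{eq:psi} at $z_k,z_k'$ and push forward:
\[
|\Psi(p_l,\alpha_l)-b_l\Psi(p_{l-1},\alpha_{l-1})|\lesssim e^{\beta k-ck}.
\]
Add these estimates, pull back along the orbit of $y'$, and apply \eqref{eq:psi} at $y',y$. This proves \eqref{eq:hom} with $a=\iota_{y'y}f_*^{-k}a_N\cdots a_1f_*^k$ and the analogous $b$. The number $N$ affects only $C$.

\medskip\noindent\emph{Step 2. There are $\delta>0$, depending only on $A$, and a point $y=y(k)$ such that, for every $\alpha$,}
\begin{equation}\label{eq:flat}
\big\|\partial_v|_{v=0}\Psi(y,v+\alpha)\big\|\lesssim e^{-\delta k/2}.
\end{equation}

Fix any $x$. By (c) and Step 1, every $v\in V_x$ with $|v|\le1$ has automorphisms $a_v$ of $V_x$ and $b_v$ of $B_x$ such that $[a_v],[b_v]\le Ce^{K\e k}$ and
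\begin{equation}\label{eq:hom2}
|\Psi(x,v+\alpha)-b_v\Psi(x,a_v\alpha)|\lesssim e^{-ck}.
\end{equation}
Let $\e\le\delta\le1$. Color the points $v$ of the cube of side $e^{-\delta k}$ centered at $0$, so that the pairs $(a_v,b_v)$ of one color differ by at most $e^{-\delta k}$. It is enough to use $M\le Ce^{K\delta k}$ colors.

Subdivide the cube into $(10q)^q$ equal cubes, and repeat this $p$ times, where $p$ is the least integer with $(1-(10q)^{-q})^p<1/M$. Some color meets a proportion at least $1/M$ of the final cubes. It cannot miss a child of every earlier cube, by the choice of $p$. So it meets all the children of some cube, whose side $\ell$ satisfies
\[
C^{-1}e^{-K\delta k}\le\ell\le e^{-\delta k}.
\]
We obtain points $v_0,\dots,v_q$ of one color such that each $(v_i-v_0)/\ell$ is within $1/(5q)$ of the $i$-th coordinate vector in the maximum norm. These vectors form a basis with bounded condition number.

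Choose $j\ge0$ such that $e^{-\chi j}$ is comparable to $\ell e^{\delta k/2}$. Then $j\le K\delta k+C$. Put
\[
\varphi(u)=e^{-\beta j}\Psi\big(x,v_0+e^{-\chi j}(u+\alpha)\big),\qquad u_i=e^{\chi j}(v_i-v_0).
\]
The lengths $|u_1|,\dots,|u_q|$ are comparable to $e^{-\delta k/2}$. By (c) and \eqref{eq:psij}, $\|D^2\varphi\|\lesssim1$ on the unit ball. Applying \eqref{eq:hom2} to $e^{-\chi j}\alpha$ gives
\[
|\varphi(u_i)-b_{v_i}\Psi_j(x,a_{v_i}\alpha)|\lesssim e^{K\delta k-ck}\qquad(0\le i\le q).
\]
The constants $K,c$ here do not depend on $\delta$. Fix $\delta$ with $K\delta-c\le-\delta$, and then take $\e$ much smaller than $\delta$. Since the $v_i$ have one color, \eqref{eq:psij} yields $|\varphi(u_i)-\varphi(0)|\lesssim e^{-\delta k}$. Taylor's formula now gives $\|D\varphi(0)\|\lesssim e^{-\delta k/2}$, for every $\alpha$.

Let $y_0$ be the point that (c) associates with $v_0$, and let $y$ be any $j$-th preimage of $y_0$. By (a) and (c),
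\[
\Psi(y,\alpha)=\tilde b\,e^{-\beta j}\Psi(x,v_0+e^{-\chi j}\tilde a\alpha)
\]
for isomorphisms with $[\tilde a],[\tilde b]\le Ce^{K\e k}$. This proves \eqref{eq:flat}.

\medskip\noindent\emph{Step 3.} Fix a point $x$, an affine map $\alpha$ and a vector $v\in V_x$. Apply Step 1 to $x$ and $y(k)$, and integrate \eqref{eq:flat} along the segment from $a\alpha$ to $av+a\alpha$. We get
\[
|\Psi(x,v+\alpha)-\Psi(x,\alpha)|\le C_{\alpha,v}\,e^{K\e k}\big(e^{-ck}+e^{-\delta k/2}\big)\longrightarrow0 .
\]
Thus every mollification of $\vartheta_x$ by a linear rescaling of $\eta$ is constant, and so is $\vartheta_x$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stable}}

Write $\cP^g_w$ for the polynomial spaces of $g$. We prove by induction on $i$ the statement
\[
(\mathrm I_i)\qquad u\circ H|_{W^i(x)}\in\cP_w(x)|_{W^i(x)}\quad\text{for all }x,\ w\le\chi_1,\ u\in\cP^g_w(Hx).
\]
The statement $(\mathrm I_0)$ is trivial.

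We first need a growth bound. Let $R\ge2$. By \eqref{eq:rate}, an iterate $F^k$ with $k\le(1+K\e)\log R+1$ maps the box $\{|t_l|\le R^{\chi_l}\text{ for all }l\}$ into a stable disc of bounded radius. Since $u\circ H=(u\circ G^{-k})\circ H\circ F^k$, we obtain
\begin{equation}\label{eq:growth}
|u\circ H|\le CR^{w+K\e}\|u\|\quad\text{on this box}.
\end{equation}
In particular, if $u\circ H|_{W^i(x)}$ is a polynomial, its weight is at most $w$.

Assume $(\mathrm I_{i-1})$. On $W^i(x)$ use the adapted coordinates $\tau=(t_1,\dots,t_{i-1})$ and $s=t_i$. The leaves of $W^{i-1}$ are the level sets of $s$. Therefore
\[
u\circ H(\tau,s)=\sum_{\nu\le w}\theta_\nu(s)(\tau),
\]
where $\theta_\nu$ is a continuous function with values in the homogeneous polynomials of weight $\nu$ in $\tau$. By \eqref{eq:growth}, $\theta_\nu(s)=o(|s|^r)$ at infinity.

By \eqref{eq:tri}, each of the following maps is of the form
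\begin{equation}\label{eq:change}
(\tau,s)\mapsto\big(P^0(\tau)+P^1(\tau,s),\ a(s-v)\big):
\end{equation}
a change of adapted chart, the map $F$, and a change of base point within $W^i(x)$. Here $P^0$ is an invertible weighted homogeneous polynomial map. The component of the polynomial $P^1$ corresponding to $t_l$ has weight strictly less than $\chi_l$ in the variables $\tau$. In the first two cases $v=0$.

The variable $s$ thus ranges over a vector bundle $V$ on $\TT^d$, with transition maps $a$. The homogeneous polynomials of weight $\nu$ in $\tau$ form a bundle $Q_\nu$, with transition maps given by $P^0$. By Lemma \ref{lem:poly} and \eqref{eq:rate}, both bundles are narrow, and $V$ has rate $-\chi_i$. The pullback $\Gamma_w$ of $\cP^g_w/\cP^g_{<w}$ by $h$ is narrow as well.

Suppose that $(\mathrm I_i)$ fails. Let $w$ be the least weight for which some $u\circ H|_{W^i(x)}$, with $u\in\cP^g_w(Hx)$, is not a polynomial. For this $w$, let $\nu$ be the largest weight for which some $\theta_\nu$ is not a polynomial, as $x$, $u$ and the adapted chart vary.

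Under \eqref{eq:change}, the coefficient $\theta_\nu(s)$ is replaced by $\theta_\nu(a(s-v))\circ P^0$, plus contributions of the coefficients of larger weight. These contributions are polynomials in $s$. Their sum has degree less than $r$, by the growth bound. Hence the distributional derivative $D_s^r\theta_\nu$ transforms as a tensor. It is linear in $u$, and it vanishes for $u\in\cP^g_{<w}(Hx)$ by the choice of $w$. It defines a distribution $\vartheta_x$ on $V_x$ with values in
\[
B_x=\operatorname{Hom}\big(\Gamma_w(x),Q_\nu(x)\big)\otimes\operatorname{Sym}^rV_x^*.
\]
The bundle $B$ is narrow. Since $H$ commutes with the deck transformations, $\vartheta_x$ depends only on the projection of $x$ to $\TT^d$.

We check the hypotheses of Proposition \ref{prop:key}.
\begin{itemize}
\item Property (a) follows from $G\circ H=H\circ F$.
\item For (b), choose the adapted charts and a basis of $\cP^g_w(Hx)$ to be H\"older in $x$. As $H$ is H\"older, $u\circ H(\tau,s)$ is H\"older in $x$ on bounded sets. So is $\theta_\nu(s)$, which is recovered from it by interpolation in $\tau$.
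\item For (c), move the base point to the point of $W^i(x)$ with coordinates $(0,v)$. The transition maps for $f$ and for $g$ are bounded together with their inverses.
\end{itemize}
So $\vartheta_x$ is constant, and every $\theta_\nu$ is a polynomial. This contradiction proves $(\mathrm I_i)$.

By $(\mathrm I_m)$, the map $t^{Hx}\circ H\circ(t^x)^{-1}$ is a polynomial of bounded degree. It is uniformly bounded on the unit ball, so its coefficients are bounded. Hence $h$ is uniformly $C^\infty$ along stable leaves. Exchanging $f$ and $g$ gives the same for $h^{-1}$. \qed

\section{Rigidity of the unstable web}\label{sec:web}

The maps in this section need not be close to linear, and the conventions on constants are dropped.

\subsection{Two regularity lemmas}

\begin{lemma}\label{lem:web}
Let $H$ be a H\"older map from a neighborhood of $x_0\in\RR^d$ to $\RR^d$. Let $\cW_1,\dots,\cW_p$ be foliations near $x_0$ with uniformly $C^\infty$ leaves and H\"older tangent bundles $E_a$. For each $a$, assume one of the following:
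\begin{enumerate}
\item[(i)] $H$ maps local leaves of $\cW_a$ into local leaves of a foliation of the same kind, with tangent bundle $E_a'$;
\item[(ii)] $H$ is uniformly $C^\infty$ along $\cW_a$, in which case we put $E_a'=0$.
\end{enumerate}
Suppose that every covector $\xi\ne0$ satisfies
\begin{equation}\label{eq:elliptic}
\bigcap_{a:\ \xi|E_a(x_0)\ne0}E'_a(Hx_0)=0 .
\end{equation}
Then $H$ is $C^\infty$ near $x_0$.
\end{lemma}

\begin{proof}
By compactness there are a neighborhood $U$ of $x_0$ and a finite cover of the nonzero covectors by open cones $\Omega$ with the following property. Each $\Omega$ has a set $J$ of indices and continuous unit fields $e_a\in E_a$, $a\in J$, such that on $U$ we have $\xi(e_a)\ne0$ for $\xi\in\Omega$, and $\bigcap_{a\in J}E'_a\circ H=0$.

Let $\theta<1$ be a common H\"older exponent of $H$ and the bundles, and put $\kappa=\theta^2$. Suppose that $H\in C^\alpha_{\rm loc}(U)$ for a noninteger $\alpha\ge\theta$. We show that $H\in C^{\alpha'}_{\rm loc}(U)$ for all $\alpha'<\alpha+\kappa/2$. Iterating this proves the lemma.

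Let $x$ range over a compact subset of $U$. Let $T$ be the Taylor polynomial of $H$ at $x$ of degree $\lfloor\alpha\rfloor$, and put $R=H-T$. On $B(x,3\rho)$ we have $|R|\le C\rho^\alpha$, and
\begin{equation}\label{eq:R}
|R(y)-R(y')|\le C\rho^{\alpha+\kappa}\quad\text{if }|y-y'|\le C\rho^{1+\theta}.
\end{equation}
Let $\pi_a$ be the orthogonal projection with kernel $E'_a(Hx)$. We claim that, for $y\in B(x,\rho)$, the function
\[
t\mapsto\pi_aR(y+te_a(x)),\qquad|t|\le\rho,
\]
is within $C\rho^{\alpha+\kappa}$ of a polynomial of degree at most $\lfloor\alpha\rfloor+1$.

The leaf $\cW_a(y)$ contains a uniformly smooth curve $\gamma(t)$ within $C\rho^{1+\theta}$ of this segment. By \eqref{eq:R} and Taylor's formula, it suffices to approximate $\pi_aR(\gamma(t))$ by a uniformly smooth function. In case (ii) it is such a function. In case (i), the curve $H\gamma$ lies in a local leaf with equation $\pi_az=\varphi(z)$, where $\varphi$ is uniformly smooth and $\|D\varphi\|\le C\rho^\kappa$ on $B(Hx,C\rho^\theta)$. Therefore
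\[
\pi_aR(\gamma)=\varphi(H\gamma)-\pi_aT(\gamma)=\varphi(T\gamma)-\pi_aT(\gamma)+O(\rho^{\alpha+\kappa}),
\]
which proves the claim.

Let $\psi$ be a Schwartz function whose Fourier transform has compact support in one cone $\Omega$, and put $\psi_\delta=\delta^{-d}\psi(\cdot/\delta)$. For $a\in J$, all moments of $\psi$ vanish on every line parallel to $e_a(x)$. Multiply $H$ by a cutoff, and take $\rho=\delta^{1-\zeta}$ with $\zeta>0$ so small that $\rho^{\alpha+\kappa}\le\delta^{\alpha+\kappa/2}$. The tails of $\psi_\delta$ outside $B(0,\rho)$ contribute less than any power of $\delta$. Integrating first along these lines gives
\[
|\pi_a(H*\psi_\delta)(x)|\le C\delta^{\alpha+\kappa/2}\qquad(a\in J).
\]
These projections are jointly injective, so the same bound holds without $\pi_a$. By a partition of unity on an annulus of covectors, it holds for the Littlewood--Paley pieces of $H$. The Littlewood--Paley characterization of H\"older spaces gives the required regularity.
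\end{proof}

\begin{lemma}\label{lem:spread}
If a conjugacy $h$ between $f,g\in\cN(\TT^d)$ is $C^\infty$ on a nonempty open set, then it is a $C^\infty$ diffeomorphism.
\end{lemma}

\begin{proof}
Use uniformly smooth charts on the local unstable manifolds, depending continuously on the orbit $\hat x$. Let $h_{\hat x}$ be $h$ in these charts, restricted to the ball of radius $\delta$, and put $M(\hat x)=\|D^rh_{\hat x}\|_{C^0}$.

Choose $k$ such that the inverse branch $P$ of $f^k$ along unstable manifolds has $\|DP\|\le1/2$ in the charts. Choose any $r$ so large that $2^{-r}\|Dg^k\|\le1/4$. If $\hat y$ is the $k$-th shift of $\hat x$, then $h_{\hat y}=g^k\circ h_{\hat x}\circ P$. When $h_{\hat x}$ is smooth, the chain rule gives
\[
M(\hat y)\le\tfrac14M(\hat x)+C\sum\prod_l\|D^{j_l}h_{\hat x}\|_{C^0},
\]
where the sum is over tuples with $1\le j_l<r$ and $\sum_lj_l\le r$.

Let $\omega$ bound the oscillation of the maps $h_{\hat x}$, so that $\omega\to0$ as $\delta\to0$. The interpolation inequality
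\[
\|D^jh_{\hat x}\|_{C^0}\le C\omega^{1-j/r}M(\hat x)^{j/r}+C\omega\delta^{-j}
\]
holds with $C$ independent of $\delta$. In the resulting bound, a term linear in $M(\hat x)$ comes from at least two factors and so carries a factor $\omega$. All other terms are sublinear. For small $\delta$ we conclude that
\[
M(\hat y)\le\tfrac12M(\hat x)+C_\delta .
\]

Thus $M$ is uniformly bounded on all orbits whose past, at some time divisible by $k$, visits a fixed small ball inside the set where $h$ is smooth. These orbits are dense in the inverse limit, because the Anosov map $f^k$ is transitive. By the Arzel\`a--Ascoli theorem, $h$ is uniformly $C^{r-1}$ along all unstable manifolds, for every large $r$.

The same argument with time reversed applies to stable manifolds. Lemma \ref{lem:web}, applied to $\cF^s$ and $\cF^u$, shows that $h$ is $C^\infty$. By Sard's theorem $Dh$ is invertible somewhere. So $h^{-1}$ is smooth on an open set, and hence everywhere.
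\end{proof}

\subsection{Irreducible maps}

Put $Z_f(x)=\bigcap_nE^u_n(x)$. A $C^1$ curve tangent to $E^u$ lies in an unstable leaf, since its backward images shrink. A curve tangent to $Z_f$ therefore lies in a leaf of every $\cF^u_n$. Along it, both $\Phi(x)$ and $\Phi(x+n)$ move parallel to $L^u$. Since $\sigma_n$ takes values in $L^s$,
\begin{equation}\label{eq:const}
\sigma_n\circ\Phi\ \text{ is constant on every $C^1$ curve tangent to }Z_f .
\end{equation}

\begin{proposition}\label{prop:kernel}
If $f\in\cN(\TT^d)$ is not special and $A$ is irreducible, then $Z_f(x)=0$ for some $x$.
\end{proposition}

\begin{proof}
Suppose that the minimal dimension $j$ of $Z_f$ is positive. It is attained on an open $\ZZ^d$-invariant set $U$. On $U$ the bundle $Z_f$ is continuous, being locally a finite intersection of constant dimension. Since
\[
Z_f(Fx)\subset\bigcap_nE^u(Fx+An)=DF\,Z_f(x),
\]
we have $F(U)\subset U$, and $DF$ preserves $Z_f$ on $U$.

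We construct a flow tangent to $Z_f$. Take a small ball in $U$ and a linear map $p:\RR^d\to\RR^j$ that is injective on $Z_f$ over this ball. Let $X=\beta\cdot(p|Z_f)^{-1}e_1$, where $\beta\neq0$ is a smooth function supported in the ball.

The continuous field $X$ is uniquely integrable. Indeed, fix $x$ in the ball. Among the local defining functions of the leaves $\cF^u_n(x)$, choose $d-j$ whose differentials are independent at $x$. Their common zero set is a smooth $j$-manifold, on which $p$ is a chart near $x$. It contains every short integral curve through $x$, and in the chart such a curve solves a smooth differential equation. So $X$ generates a continuous flow $\phi$.

In linear coordinates, consider two families of flows. The first consists of the conjugates of $\phi$ by the maps $\Phi T_nF^k$, with $n\in\ZZ^d$ and $k\ge0$. The second consists of the translation flows along a basis of $L^s$ and their conjugates by the maps $\tilde T_n$. The maps $\tilde T_n$ permute all these flows. As $L^s$ has dense image in the torus, Lemma \ref{lem:trans}(1) allows us to apply Proposition \ref{prop:orbit}.

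We have $A\cG A^{-1}\subset\cG$, so $L_\cG$ is $A$-invariant. It contains $L^s$, and $\phi$ moves some points along unstable leaves. Hence $L'=L_\cG\cap L^u$ is a nonzero invariant subspace.

Fix $z\in L'$ and $n\in\ZZ^d$. For large $k$, the points $0$ and $A^{-k}z$ are joined by a bounded number of flow segments of bounded duration. Apply $A^k$ to this chain. Along the image of a segment from the first family, $\sigma_n$ is constant by \eqref{eq:const}. The image of a segment from the second family has diameter tending to zero. By uniform continuity, $\sigma_n(z)=\sigma_n(0)$.

Since $L'$ has dense image in the torus, Lemma \ref{lem:trans}(2) shows that every $\sigma_n$ vanishes. So $f$ is special, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upgrade}]
The map $g$ is not special either. By Proposition \ref{prop:kernel}, there are a point $x_0$ and finitely many $n$ such that the corresponding unstable subspaces of $g$ at $Hx_0$ have zero intersection. As $H$ commutes with $T_n$, it maps $\cF^u_n$ to the corresponding foliation of $g$.

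Apply Lemma \ref{lem:web} with these foliations in case (i) and with $\cF^s$ in case (ii). If $\xi|E^s\ne0$, then \eqref{eq:elliptic} is clear. Otherwise $\xi$ is nonzero on every $E^u_n$, and \eqref{eq:elliptic} holds by the choice of $x_0$. So $H$ is smooth near $x_0$, and Lemma \ref{lem:spread} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\cU$ from Theorem \ref{thm:stable}. By Proposition \ref{prop:basic}(4), the special maps form one topological class. If $f$ is not special, apply Theorems \ref{thm:stable} and \ref{thm:upgrade}.
\end{proof}

\subsection{Typical maps}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
By continuity, finitely many bundles $E^u_n$ span $\RR^d$ and have zero intersection on some open set $U$. For $x\in U$, the intersection of the corresponding local leaves $\cF^u_n(x)$ has $x$ as an isolated point.

We claim that $Z_g(Hx_0)=0$ for some $x_0\in U$. Otherwise $Z_g$ is a continuous nonzero bundle on an open subset of $H(U)$. By Peano's theorem it has a nonconstant integral curve. The preimage of this curve under $H$ lies in a leaf of every $\cF^u_n$, which contradicts the previous paragraph.

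Apply Lemma \ref{lem:web} at $x_0$ to $\cF^s$ and sufficiently many $\cF^u_n$, all in case (i). If $\xi|E^s\ne0$, choose $n$ with $\xi|E^u_n\ne0$. The corresponding stable and unstable subspaces of $g$ have zero intersection, so \eqref{eq:elliptic} holds. If $\xi|E^s=0$, it holds because $Z_g(Hx_0)=0$. Lemma \ref{lem:spread} shows that $h$ is a $C^\infty$ diffeomorphism.

The hypothesis is $C^1$-open. It involves finitely many backward orbits, and each unstable subspace is determined up to a small error by a finite piece of its orbit, which persists under perturbation.

For density we use a local perturbation, as in \cite{Pr}. Take a nonperiodic point $x$, an integer $k$, and points $y_1,\dots,y_d\in f^{-k}(x)$ with distinct images under $f$. Choose small neighborhoods $U_a$ of the $y_a$ such that $f$ is injective on their union and they avoid all $f^j(y_b)$ with $1\le j\le k$. Every point has at least two preimages, and at most one of them lies in $\bigcup_aU_a$. So each $y_a$ has a backward orbit that avoids this union at all negative times.

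Replace $f$ by $f\circ\psi$, where $\psi$ is $C^\infty$-close to the identity, is supported in $\bigcup_aU_a$, and fixes every $y_a$. The $d$ chosen backward orbits of $x$ persist. The derivatives $D\psi(y_a)$ move their unstable subspaces at $x$ independently to arbitrary nearby positions. A generic $d$-tuple of subspaces of a given dimension strictly between $0$ and $d$ spans $\RR^d$ and has zero intersection.
\end{proof}

\section{Appendix: Orbits of groups generated by flows}

We prove Proposition \ref{prop:orbit}. An \emph{isotopy} is a jointly continuous family $\gamma_s\in\cG$, $0\le s\le1$, with $\gamma_0=\mathrm{Id}$. The inverses are then jointly continuous, and every element of $\cG$ is the end of an isotopy. The sets $\cG_Nx$ are compact, and the relation $y\in\cG_Nx$ is closed and symmetric.

Let $X_N$ be the set of points $x$ with the following property: if an isotopy satisfies $|\gamma_sx-x|<1/N$ for all $s$, then $\gamma_1x\in\cG_Nx$. These sets are closed and increase with $N$.

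\begin{lemma}\label{lem:plaque}
Every point of $\RR^d$ belongs to some $X_N$.
\end{lemma}

\begin{proof}
We use \v Cech cohomology with integer coefficients, and Alexandroff's theorem \cite{HW,Bre}: a compact subset of $\RR^d$ of covering dimension $j$ has a relatively open subset $U$ with $H^j_c(U)\ne0$, while $H^{j+1}_c$ vanishes on all its relatively open subsets.

Fix $x$, and let $j$ be the maximal dimension of the sets $\cG_Nx$. By the countable sum theorem, every compact subset of the orbit $\cG x$ has dimension at most $j$. Take a relatively open $U\subset\cG_{N_0}x$ and a nonzero homomorphism $\zeta:H^j_c(U)\to\QQ/\ZZ$.

Let $U_0$ be the union of the open sets $V\subset U$ such that $\zeta$ kills the image of $H^j_c(V)$. Since $H_c^{j+1}$ vanishes, the Mayer--Vietoris sequence shows that this property passes to finite unions. By compactness of supports it passes to $U_0$. So $P=U\setminus U_0$ is nonempty and locally compact, and the exact sequence
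\[
H^j_c(U_0)\to H^j_c(U)\to H^j_c(P)\to0
\]
shows that $\zeta$ descends to $H^j_c(P)$. By the definition of $U_0$,
\begin{equation}\label{eq:support}
H^j_c(V)\to H^j_c(P)\ \text{ is nonzero for every nonempty open }V\subset P.
\end{equation}
After applying an element of $\cG$, we may assume that $x\in P\subset\overline P\subset\cG_{2N_0}x$. The set $B=\overline P\setminus P$ is compact and does not contain $x$.

It suffices to show that $\gamma_1x\in\overline P$ for every isotopy such that $\gamma_sx$ avoids $B$. Suppose that this fails, and put
\[
Y=\bigcup_s\gamma_s^{-1}\overline P,\qquad Y'=\gamma_1^{-1}\overline P\cup\bigcup_s\gamma_s^{-1}B .
\]
These are compact subsets of $\cG x$. The set $V=\overline P\setminus Y'$ is open in $P$ and contains $x$. Consider
\[
H^j(Y,Y')\to H^j(\overline P\cup Y',Y')=H^j_c(V)\to H^j_c(P)=H^j(\overline P,B).
\]
The first map is onto because $\dim Y\le j$. The second is nonzero by \eqref{eq:support}. Their composition is induced by the inclusion $(\overline P,B)\to(Y,Y')$. But $\gamma_s^{-1}$ is a homotopy of pairs from this inclusion to a map with image in $Y'$. So the composition is zero, a contradiction.
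\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:orbit}]
By Lemma \ref{lem:plaque} and Baire's theorem, some $X_N$ contains an open ball. A normalizing homeomorphism sends a compact subset of $X_N$ into some $X_{N'}$, and the images of the ball under such homeomorphisms cover $\RR^d$. Hence every compact set is contained in some $X_N$.

Call a path $c(s)=\gamma_sy-y$ a \emph{trace}. We claim that for every trace $c$ and every compact set $D$ there is $N$ such that
\begin{equation}\label{eq:trace}
z\pm c(s)\in\cG_Nz\qquad(z\in D,\ 0\le s\le1).
\end{equation}
Let $D'=D+c([0,1])$, and choose $N$ such that $X_N$ contains a neighborhood of $D'$. Take $z\in D'$ and an interval $[s_0,s_1]$ on which $|c(s)-c(s_0)|<1/N$. Choose normalizing homeomorphisms $T_i$ converging uniformly to the translation by $z-\gamma_{s_0}y$.

The isotopy $T_i\gamma_s\gamma_{s_0}^{-1}T_i^{-1}$, $s\in[s_0,s_1]$, moves the point $T_i\gamma_{s_0}y$ along a path that converges uniformly to $z+c(s)-c(s_0)$. For large $i$ this point belongs to $X_N$, so $T_i\gamma_{s_1}y\in\cG_NT_i\gamma_{s_0}y$. In the limit,
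\[
z+c(s_1)-c(s_0)\in\cG_Nz .
\]
Subdividing $[0,s]$ into a bounded number of such intervals proves \eqref{eq:trace} with the plus sign. The minus sign follows by symmetry of the relation, after enlarging $D$.

Let $L_\cG$ be the span of all values of all traces. Every orbit lies in a translate of $L_\cG$. Choose finitely many traces whose values span $L_\cG$, and let $\Sigma$ be the union of their images and the negatives of these images. The group generated by $\Sigma$ is path-connected. By Yamabe's theorem \cite{Ya} it is a linear subspace, so it equals $L_\cG$. By Baire's theorem, some finite sum $\Sigma+\dots+\Sigma$ has interior in $L_\cG$. A longer sum then contains the ball of radius $R$ in $L_\cG$. Applying \eqref{eq:trace} to each summand in turn proves the proposition.
\end{proof}

\end{document}
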